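\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ftwo}{\mathbb{F}_2}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\uX}{\mathfrak{u}_X}
\newcommand{\HH}{\mathit{HH}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\title[Sharp Unknotting Bounds and Long Knight Moves]{The Lee Spectral Sequence, Sharp Unknotting Bounds, and Long Knight Moves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Alishahi and Dowlin proved that the $X$-torsion order of the Lee homology of a knot is at most its unknotting number. We determine all pairs of values that these two invariants take. In particular, for every $n$ the Lee differential $d_n$ is nonzero for some knot of unknotting number $2n-1$, the least value possible. This answers a question of Manolescu and Marengon. We also show that the Knight Move Conjecture stays false when moves of any bounded length are allowed.
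\end{abstract}
\maketitle

\section{Introduction}

The homology $H_{Kh}(K)$ introduced by Khovanov in \cite{Kh} is the $E_1$ page of a spectral sequence due to Lee \cite{Lee}. Over $\Q$, its differential $d_n$ has bigrading $(1,4n)$, and its limit lies in bigradings $(0,s\pm1)$, where $s$ is Rasmussen's invariant \cite{Ras}. Write $\Q\{i,j\}$ for a copy of $\Q$ in bigrading $(i,j)$. It follows that $H_{Kh}(K)$ splits into one \emph{pawn move} $\Q\{0,s-1\}\oplus\Q\{0,s+1\}$ and \emph{knight moves}
\[ \Q\{i,j\}\oplus\Q\{i+1,j+4l\} \]
of various \emph{lengths} $l\ge1$. The Knight Move Conjecture \cite{BN1} predicted that there is always such a splitting in which every length is $1$.

In \cite{AD}, Alishahi and Dowlin studied Lee homology as a module over $\Q[X]$. They proved that its maximal torsion order $\uX(K)$ satisfies
\begin{equation}\label{eq:AD}
\uX(K)\le u(K),
\end{equation}
where $u$ is the unknotting number. Thus $d_n\neq0$ forces $u(K)\ge 2n-1$, and the conjecture holds when $u(K)\le2$. Manolescu and Marengon then found a counterexample with $u(K)=3$ and $d_2\ne0$, and they asked the following.

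\begin{ques}[\cite{MM}]\label{q}
For each $n\ge3$, is there a knot for which $d_n\neq0$?
\end{ques}

The bound \eqref{eq:AD} has since been refined using integer coefficients, gradings and rational tangle replacements \cite{ILM,LMZ}, and the integral invariant $\lambda$ of \cite{ILM} is unbounded. However, the largest value of $\uX$ that we have found in the literature is $4$, obtained by computer by Sch\"utz \cite{Sch}. This is too small to give $d_3\neq0$.

In this paper we replace \eqref{eq:AD} by the exact relation between the two invariants.

\begin{thm}\label{thm:A}
There is a knot $K$ with $\uX(K)=a$ and $u(K)=b$ if and only if $a=b=0$ or $1\le a\le b$.
\end{thm}

So \eqref{eq:AD} is attained for every unknotting number, and Question \ref{q} has a positive answer in the strongest form that \eqref{eq:AD} permits.

\begin{cor}\label{cor:A}
For every $n\ge1$ there is a knot with $u(K)=2n-1$ and $d_n\ne0$.
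\end{cor}

A long differential does not by itself exclude a splitting into short knight moves, because the splitting need not come from the spectral sequence. Our second theorem excludes it.

\begin{thm}\label{thm:B}
There is a constant $C$ such that, for every $\ell\ge1$, some knot with $u(K)\le C\ell$ has Khovanov homology that does not split into a pawn move and knight moves of length at most $\ell$.
\end{thm}

By \eqref{eq:AD}, such a knot has $u(K)\ge2\ell+1$, so the linear growth is optimal. Our constant is far from optimal, and we do not know whether $2\ell+1$ can be attained for $\ell\ge2$.

To build the knots, we draw a surface on the boundary of a handlebody, replace its bands by clasps, and twist the handles many times. The homology in the top homological degree then has generators indexed by quotients of a graph. Torsion of high order appears when every path between two such quotients passes through a graph of much larger rank. We force this with double covers for Theorem \ref{thm:A}, and with expanders for Theorem \ref{thm:B}.

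The passage from many full twists to Hochschild homology is due to Rozansky \cite{Roz}. It was extended to several handles by Willis \cite{Wil}, and to the Lee deformation by Manolescu, Marengon, Sarkar and Willis \cite{MMSW}; see also \cite{HRW}. Lemma \ref{lem:twist} and Proposition \ref{prop:HH} are the versions of their results that we need, and we include proofs. The module that appears is essentially a Bar-Natan skein module \cite{AF}, and Kaiser \cite{Kai} described such modules by tunneling between incompressible surfaces. Our torsion classes are modeled on differences of two surfaces, as in \cite{HKMPS,Hay}. The examples of \cite{MM,Sch} also come from full twists.

\section{Background}

\subsection{The Lee Complex}\label{sec:lee}
Let $\cA=\Q[X,t]/(X^2=t)$ be the Frobenius algebra over $\Q[t]$ with $\Delta(1)=X_1+X_2$. We write $H_{Lee}(L)$ for the homology that it assigns to an oriented link \cite{KhF}, normalized as in \cite{AD}. Setting $t=0$ in the complex gives $H_{Kh}(L)$. \emph{Degree} means quantum degree unless we say otherwise. The variable $X$ has degree $-2$, and $q^k$ denotes a shift of degree by $k$.

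For a knot, $H_{Lee}(K)$ is a finitely generated $\Q[X]$-module. Modulo torsion it is free on one generator of bigrading $(0,s(K)+1)$. The differential $d_n$ is nonzero exactly when $H_{Lee}(K)$ has a summand $\Q[t]/(t^n)$.

A point $p$ of a diagram gives a \emph{dot} operator $X_p$, which changes sign up to homotopy when $p$ passes through a crossing \cite{HN}, \cite[Section 3]{AD}. Fix a checkerboard coloring, and let $\epsilon(p)=\pm1$ record the color to the left of the oriented strand at $p$. On homology, $Y_p=\epsilon(p)X_p$ depends only on the component of $p$. Reidemeister maps commute with dots placed away from the move. Hence the homology of any diagram of a $c$-component unlink lies in homological degree $0$, and it is free over the algebra $\cA^{\otimes c}$ of dots on one generator, written $1$, of degree $c$.

\begin{lem}\label{lem:saddle}
Let $L$ and $L'$ be unlink diagrams related by an oriented saddle, where $L$ has one more component than $L'$. Let $p,p'$ lie on the two arcs of $L$ at the saddle. The merge map sends $1$ to a nonzero multiple of $1$, and the split map sends $1$ to a nonzero multiple of $(X_p+X_{p'})1$. The same holds when $t=0$.
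\end{lem}

\begin{proof}
The merge map has degree $-1$, so it sends $1$ to a multiple of $1$. The merge followed by the split is $X_p+X_{p'}$, which is nonzero on $1$.
\end{proof}

\subsection{Tangles and the Arc Algebra}
We use Bar-Natan's category of crossingless tangles and dotted cobordisms over $\Q[t]$; see \cite{BN2} and \cite[Section 2.1]{MMSW}. The complex $[T]$ of an oriented tangle is an isotopy invariant up to homotopy equivalence, and closed circles can be removed by delooping.

A \emph{box} is a rectangle with $2m$ points on the bottom and $2m$ on the top, oriented alternately up and down. Every crossingless tangle is compatible with this orientation, and in any diagram all endpoints of a box have the same sign $\epsilon$. For crossingless matchings $a,b$ of $2m$ points, the \emph{split} tangle $\langle a|b\rangle$ has $a$ at the bottom and $b$ at the top. We also call direct sums of shifts of such tangles split.

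Khovanov's arc algebra \cite{KhT} is $\Lambda_m=\bigoplus_{a,b}\Hom(b,a)$. Its degree $0$ part is spanned by the idempotents $\iota_a$, and everything else has negative degree. The degree $-1$ part of $\Hom(b,a)$ is spanned by the saddle if $a$ and $b$ differ by one saddle, and is zero otherwise.

The algebra is generated by idempotents, dots and saddles, and any two matchings are joined by a sequence of saddles. Indeed, suppose $a\neq b$, and repeatedly discard common arcs that join neighboring points. Some remaining arc of $b$ joins neighboring points. A saddle between the arcs of $a$ at these points gives a matching $a'$ that forms one more circle with $b$. The map $\Hom(b,a')\to\Hom(b,a)$ is a merge, hence onto, and both claims follow by induction.

A crossingless tangle $\delta$ in a box gives a $\Lambda_m$-bimodule
\[ \cF(\delta)=\bigoplus_{a,b}\Hom\big(q^{-m}\langle a|b\rangle,\delta\big). \]
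Its $(a,b)$ summand is the homology of the closure of $\delta$ by $a$ and $b$, shifted by $q^{-m}$. The functor $\cF$ sends the identity tangle to $\Lambda_m$. It restricts to an equivalence from split tangles to finitely generated graded projective bimodules.

For an algebra $\Lambda$ we write $\Lambda^{\mathrm{env}}=\Lambda\otimes\Lambda^{\mathrm{op}}$ and $\HH_i(\Lambda,M)=\Tor_i^{\Lambda^{\mathrm{env}}}(\Lambda,M)$. Thus $\HH_0(\Lambda,M)=M/[\Lambda,M]$.

\section{The Twisting Construction}

Let $V\subset S^3$ be a handlebody made from a ball and $g$ handles $D^2\times[0,1]$. A \emph{band surface} is a compact connected surface $R\subset\partial V$ that meets the $j$th handle in $m_j\ge1$ strips of the form $(\text{arc})\times[0,1]$, and whose remaining pieces are disks.

Let $\Theta$ be the graph with a vertex for each of these disks and an edge for each strip, oriented along $[0,1]$. The inclusion $R\to V$ is modeled by a map $\Theta\to\Omega$, where $\Omega$ is the rose with one petal for each handle. Let $v$ and $e$ be the numbers of vertices and edges of $\Theta$, and put $n=e-v+1=b_1(R)$.

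We mark disjoint boxes on $\partial V$. The $j$th \emph{handle box} is a rectangle $(\text{arc})\times[\frac13,\frac23]$ on the $j$th handle that spans all of its strips, so $\partial R$ crosses it in $2m_j$ parallel strands. Next choose $n$ strips whose edges form the complement of a spanning tree of $\Theta$, and place a small \emph{clasp box} across each. It has $m=1$. We choose its top and bottom so that $\partial R$ meets it in the split tangle, and so the identity tangle cuts the strip.

Let $F=F_{2m}$ be the right-handed full twist on $2m$ strands. Define $K(R,N)$ by modifying $\partial R$: put $F^N$ in each handle box and $F$ in each clasp box. The orientation of $\partial R$ induces an orientation of the result.

\begin{lem}\label{lem:u}
$K(R,N)$ is a knot, and its unknotting number is at most $n$.
\end{lem}

\begin{proof}
One crossing change in each clasp box turns $F$ into the identity. Cutting the $n$ chosen strips turns $R$ into a disk. The new link is therefore the image of the boundary of this disk under the homeomorphism of $V$ that twists each handle $N$ times. It is an unknot.
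\end{proof}

\begin{lem}\label{lem:twist}
Fix $m\ge1$.
\begin{enumerate}
\item For $N\ge1$, the homology of $\cF([F^N])$ lies in homological degree $0$. It is $\Lambda_m$ with the right action twisted by an automorphism $\phi$ that fixes idempotents and dots and rescales saddles.
\item Given $d\ge1$, for all large $N$ the complex $[F^N]$ is homotopy equivalent to a bounded complex $P$ with $P^i=0$ for $i>0$ and $P^i$ split for $i\ge-d$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The tangle obtained by capping one end of $F^N$ with a matching $b$ is isotopic to $b$. So the homology lies in homological degree $0$, and it is isomorphic to $\Lambda_m$ as a graded left module, compatibly with the right idempotents. The right action is thus given by a graded endomorphism $\phi$ that fixes idempotents.

Each strand of $F^N$ passes through an even number of crossings and returns to its own position, so $\phi$ fixes dots. For degree reasons $\phi$ sends each saddle to a multiple of itself, and this multiple is nonzero by Lemma \ref{lem:saddle}. Hence $\phi$ is an automorphism.

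(2) Let $\nu_m(N)$ be the infimum of those $\nu$ for which $[F_{2m}^N]$ is equivalent to a bounded complex that is split in homological degrees above $\nu$. Put $\nu_0(N)=-\infty$.

The twist $F_{2m}$ has $2m^2$ negative crossings and $2m(m-1)$ positive ones. The identity tangle occurs once in its cube of resolutions, in homological degree $-2m^2$. Every other resolution lies in homological degree at most $2m(m-1)$. After delooping it factors as $\delta_1\delta_2$ through $2k<2m$ through-strands, and $F_{2m}^{N-1}\delta_1\delta_2$ is isotopic to $\delta_1F_{2k}^{N-1}\delta_2$.

Resolving the last twist writes $[F_{2m}^N]$ as an iterated mapping cone of these complexes. Each may be replaced by a homotopy equivalent one, so
\[ \nu_m(N)\le\max\Big\{\nu_m(N-1)-2m^2,\ \max_{k<m}\nu_k(N-1)+2m(m-1)\Big\}. \]
By induction on $m$, we get $\nu_m(N)\to-\infty$.

For large $N$ we may therefore choose $P$ split in homological degrees at least $-d$. Suppose its top term is $P^i$ with $i>0$. By (1), the map $\cF(P^{i-1})\to\cF(P^i)$ is a surjection of projective bimodules. It has a section, so $P^i$ cancels against a summand of $P^{i-1}$, and the complementary summand is split. Repeating this removes all terms of positive homological degree.
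\end{proof}

Fix a diagram in which the boxes appear as disjoint rectangles. A \emph{state} $\sigma$ is a choice of a crossingless matching for every box; there is only one choice when $m=1$. For states $\sigma,\tau$, let $L_{\sigma,\tau}$ be obtained by filling the boxes with the split tangles $\langle\sigma_j|\tau_j\rangle$.

This link lies on $\partial V$ and misses a meridian of every handle. It therefore lies on the boundary of a ball, and it is an unlink. The same is true if some clasp boxes are filled with the identity instead.

Let $c(\sigma,\tau)$ be the number of components of $L_{\sigma,\tau}$, and put
\[ \Lambda=\bigotimes_{\text{boxes}}\Lambda_m,\qquad M=\bigoplus_{\sigma,\tau}M_{\sigma,\tau},\qquad M_{\sigma,\tau}=q^{-e-n}H_{Lee}(L_{\sigma,\tau}). \]
Note that $e+n$ is the sum of the numbers $m$ over all boxes. Cobordisms of the bottom and top matchings give left and right actions of $\Lambda$ on $M$.

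\begin{prop}\label{prop:HH}
Let $N$ be large and $K=K(R,N)$. After the actions of the saddles on $M$ are rescaled by suitable nonzero constants, the following hold:
\begin{enumerate}
\item $H^i_{Lee}(K)=0$ for $i>0$;
\item $H^0_{Lee}(K)\cong\HH_0(\Lambda,M)$, compatibly with dots outside the boxes;
\item $H^{-1}_{Lee}(K)$ is a quotient of $\HH_1(\Lambda,M)$.
\end{enumerate}
These maps preserve degree. The same statements hold for $H_{Kh}(K)$ if we set $t=0$ throughout.
\end{prop}

\begin{proof}
Let $D$ be the part of the diagram outside the boxes, and let $n_+$ be its number of positive crossings. In each handle box use the complex of Lemma \ref{lem:twist}(2) with $d=n_++2$. In each clasp box use the cube of resolutions of $F_2$. This cube lies in homological degrees $-2,-1,0$, and its only non-split term is the identity, in degree $-2$. Let $P$ be the tensor product of all these complexes.

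For a crossingless filling $\delta$ of the boxes, let $G(\delta)$ be the Lee complex of $D\cup\delta$, and let $G_0(\delta)$ be its zeroth homology. The total complex of $G(P)$ computes $H_{Lee}(K)$.

For $i\ge-d$, all fillings in $P^i$ give unlinks, so $G(P^i)$ has homology only in homological degree $0$. For $i<-d$, the complex $G(P^i)$ contributes only to total homological degrees at most $-3$. The spectral sequence of the double complex gives
\[ H^i_{Lee}(K)\cong H^i(G_0(P))\qquad\text{for } i\ge-1, \]
and (1) follows.

On split fillings we have $G_0(\delta)=\cF(\delta)\otimes_{\Lambda^{\mathrm{env}}}M$, because the two additive functors agree on the objects $q^{-e-n}\langle\sigma|\tau\rangle$ and on the morphisms between them. By Lemma \ref{lem:twist}(1) and the K\"unneth formula, $\cF(P)$ is a resolution of a twisted bimodule $\Lambda_\phi$. Its terms $\cF(P^0)$ and $\cF(P^{-1})$ are projective.

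Generators of $\cF(P^{-2})$ are, by definition, morphisms out of split tangles. So there are a split object $\Pi$ and a map $\Pi\to P^{-2}$ that $\cF$ sends to a surjection. Then $\cF(\Pi)\to\cF(P^{-1})\to\cF(P^0)$ begins a projective resolution of $\Lambda_\phi$, and $G_0(\Pi)\to G_0(P^{-1})$ factors through $G_0(P^{-2})$.

Hence $H^0_{Lee}(K)=\Tor_0(\Lambda_\phi,M)$, and $H^{-1}_{Lee}(K)$ is a quotient of $\Tor_1(\Lambda_\phi,M)$. Moving the twist from $\Lambda$ to $M$ rescales the saddles, which proves (2) and (3). The argument is unchanged when $t=0$.
\end{proof}

From now on $N$ is large and $M$ carries this rescaled action.

We next express degrees in terms of graphs. A matching at one end of a handle box cuts out disks that continue the surface $R$. These disks partition the strips of that handle into \emph{blocks}, and a saddle either merges two blocks or splits one.

Let $\Theta_\sigma$ be the quotient of $\Theta$ in which the edges of each block of $\sigma$ are identified, together with their endpoints. Write $|\sigma|$ for its number of edges and $r(\sigma)$ for its first Betti number. The map $\Theta\to\Omega$ factors through $\Theta_\sigma$.

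More generally, identify the initial vertices of the edges in each block of $\sigma$, and the terminal vertices of the edges in each block of $\tau$. Let $v(\sigma,\tau)$ be the number of vertex classes that result.

\begin{lem}\label{lem:deg}
The generator of $M_{\sigma,\tau}$ has degree $2v(\sigma,\tau)-|\sigma|-|\tau|-1$.
\end{lem}

\begin{proof}
The link $L_{\sigma,\tau}$ bounds a planar surface with $v(\sigma,\tau)$ components, made from $v+|\sigma|+|\tau|$ disks glued along $2e$ intervals. So
\[ c(\sigma,\tau)=2v(\sigma,\tau)-(v+|\sigma|+|\tau|-2e). \]
Subtract $e+n$ and use $n=e-v+1$.
\end{proof}

Let $w_\sigma\in H^0_{Lee}(K)$ be the class of the generator of $M_{\sigma,\sigma}$.

\begin{cor}\label{cor:w}
The classes $w_\sigma$ generate $H^0_{Lee}(K)$ over $\Q[X]$. Each $w_\sigma$ is non-torsion and has degree $1-2r(\sigma)$. In particular, $s(K)=-2\min_\sigma r(\sigma)$.
\end{cor}

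\begin{proof}
Since $K$ is a knot, every dot acts on its homology as $\pm X$. So the $w_\sigma$ generate, and their degrees are given by Lemma \ref{lem:deg}.

Let $h$ be a saddle from $\sigma$ to $\tau$, and apply the relation $h\cdot1=1\cdot h$ to $1\in M_{\sigma,\tau}$. All endpoints of a box have the same sign $\epsilon$, so the operator $X_p+X_{p'}$ of Lemma \ref{lem:saddle} acts on $H^0_{Lee}(K)$ as $\pm2X$. Hence $X^iw_\tau=\lambda X^jw_\sigma$ for some $i,j\in\{0,1\}$ and some $\lambda\neq0$.

Any two states are joined by saddles, so if one $w_\sigma$ were torsion then all would be. This is impossible, because $H^0_{Lee}(K)$ has rank one.
\end{proof}

\section{Sharpness of the Unknotting Number Bound}

In this section, the homology of surfaces, handlebodies and graphs has coefficients in $\Ftwo$. We begin with a surface that is invisible in the homology of $V$ but visible in that of every double cover. The trilinear form in the proof plays the role of a triple cup product; compare Postnikov's realization theorem \cite{Pos}.

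\begin{lem}\label{lem:R}
For each $n\ge1$ there is a band surface $R$ with $b_1(R)=n$, on a handlebody $V$ of genus $g=2n$, such that:
\begin{enumerate}
\item[(i)] the map $H_1(R)\to H_1(V)$ is zero;
\item[(ii)] for every connected double cover $\widetilde V\to V$, each lift $R\to\widetilde V$ is injective on $H_1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $z_1,\dots,z_{2n}$ be the basis of $H_1(V)$ given by the handles, and let $\xi_1,\dots,\xi_{2n}$ be the dual basis. Write $H^1(V)=U\oplus U'$, where $U$ is spanned by $\xi_1,\dots,\xi_n$ and $U'$ by the rest. Identify the vector space $U$ with the field $\mathbb{F}_{2^n}$, and let $b_k(\alpha,\alpha')$ be the $k$th coordinate of the product $\alpha\alpha'$.

Every symmetric bilinear form over $\Ftwo$ is a sum of forms $y\otimes y$, because
\[ y\otimes y'+y'\otimes y=(y+y')^{\otimes2}+y^{\otimes2}+y'^{\otimes2}. \]
So we may write $b_k=\sum_{y\in Z_k}y\otimes y$, where $Z_k$ is a set of nonzero vectors in the span of $z_1,\dots,z_n$.

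For each $k$ and each $y\in Z_k$, choose two simple closed curves on $\partial V$ whose classes in $H_1(V)$ are $y$ and $y+z_{n+k}$. Let $\mathcal C$ be the list of all these curves, and define
\[ \mu(\alpha,\chi,\psi)=\sum_{c\in\mathcal C}\alpha(c)\chi(c)\psi(c)\qquad\text{for }\alpha,\chi,\psi\in H^1(V). \]
For $\alpha,\alpha',\alpha''\in U$ we have $\mu(\alpha,\alpha',\alpha'')=0$ and $\mu(\alpha,\alpha',\xi_{n+k})=b_k(\alpha,\alpha')$. If $0\ne\alpha\in U$, the form $\mu(\alpha,\cdot,\cdot)$ thus vanishes on $U\times U$ and pairs $U$ perfectly with $U'$. It is therefore nondegenerate.

Let $R_0\subset\partial V$ be a regular neighborhood of a wedge of $n$ loops that are freely homotopic on $\partial V$ to the meridians of the first $n$ handles. Every $\gamma\in\pi_1(R_0)$ is trivial in $\pi_1(V)$. Its mod $2$ intersection number with a curve $c$ is $\alpha_\gamma(c)$, where $\gamma\mapsto\alpha_\gamma$ induces an isomorphism $H_1(R_0)\to U$.

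Let $f$ be the product, in any order, of the squared Dehn twists $T_c^2$ for $c\in\mathcal C$, supported away from the basepoint. Put $R=f(R_0)$. It is a neighborhood of a wedge of circles. After an isotopy the wedge runs straight along the handles, every handle is met, and every loop meets a handle. Then $R$ is a band surface.

Given $\chi,\psi\in H^1(V)$, define a homomorphism $\rho$ from the free group $\pi_1(V)$ by sending each free generator $x$ to
\[ \begin{pmatrix}1&\chi(x)&0\\0&1&\psi(x)\\0&0&1\end{pmatrix}\in GL_3(\Ftwo). \]
Let $\zeta$ be the unitriangular matrix whose only nonzero off-diagonal entry is in the corner. It is central among unitriangular matrices, and $\rho(x^2)=\zeta^{\chi(x)\psi(x)}$ for all $x\in\pi_1(V)$.

Applying $T_c^2$ to a loop multiplies it by one conjugate of $c^{\pm2}$ for each point where it crosses $c$. It also preserves the class of the loop in $H_1(\partial V)$. Applying the twists one at a time, we obtain
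\[ \rho(f(\gamma))=\zeta^{\mu(\alpha_\gamma,\chi,\psi)}\qquad\text{for }\gamma\in\pi_1(R_0). \]
In particular $\chi(f(\gamma))=0$ for all $\chi$, which is (i).

Now let $\widetilde V$ correspond to $\chi\neq0$. The corner entry of $\rho$ is a homomorphism from $\ker\chi=\pi_1(\widetilde V)$ to $\Ftwo$. If $\gamma$ is nonzero in $H_1(R_0)$, we can choose $\psi$ with $\mu(\alpha_\gamma,\chi,\psi)=1$. So $f(\gamma)$ is nonzero in $H_1(\widetilde V)$. The two lifts differ by a deck transformation, and (ii) follows.
\end{proof}

Fix this surface $R$. Call a state $\sigma$ \emph{full} if $H_1(\Theta_\sigma)\to H_1(\Omega)$ is onto.

\begin{lem}\label{lem:rank}
If the image of $H_1(\Theta_\sigma)\to H_1(\Omega)$ has dimension $k<g$, then $r(\sigma)\ge k+n$.
\end{lem}

\begin{proof}
Some nonzero $\chi\in H^1(\Omega)$ vanishes on the image, so $\Theta_\sigma$ lifts to the corresponding double cover of $\Omega$. By (ii), the map $H_1(\Theta)\to H_1(\Theta_\sigma)$ is injective. By (i), its $n$-dimensional image lies in the kernel of $H_1(\Theta_\sigma)\to H_1(\Omega)$.
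\end{proof}

\begin{lem}\label{lem:barrier}
Suppose that $\sigma$ and $\tau$ differ by one saddle and that exactly one of them is full. Then $M_{\sigma,\tau}$ and $M_{\tau,\sigma}$ lie in degrees at most $2-2(g+n)$.
\end{lem}

\begin{proof}
We may assume that $\tau$ is obtained from $\sigma$ by merging two blocks. Then $\Theta_\sigma\to\Omega$ factors through $\Theta_\tau$, so $\tau$ is the full state.

The two blocks are edges of $\Theta_\sigma$. Let $\Theta'$ be obtained by identifying their terminal vertices. It has $|\sigma|$ edges and $v(\sigma,\tau)$ vertices. Since $|\tau|=|\sigma|-1$, Lemma \ref{lem:deg} shows that the generator of $M_{\sigma,\tau}$ has degree $2-2b_1(\Theta')$.

The map $\Theta'\to\Theta_\tau$ folds two edges with a common endpoint, so it is onto on $\pi_1$ \cite{Sta}. Thus $H_1(\Theta')\to H_1(\Omega)$ is onto. Since $\sigma$ is not full, the two identified vertices were distinct. Hence $b_1(\Theta')=r(\sigma)+1$, and the image of $H_1(\Theta_\sigma)$ has dimension exactly $g-1$. Lemma \ref{lem:rank} now gives $b_1(\Theta')\ge g+n$.

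For $M_{\tau,\sigma}$, use the initial vertices instead.
\end{proof}

\begin{prop}\label{prop:sharp}
For this surface and large $N$, the knot $K_n=K(R,N)$ satisfies $\uX(K_n)=u(K_n)=n$ and $s(K_n)=-2n$.
\end{prop}

\begin{proof}
Let $\sigma_-$ be the state whose blocks are single strips. Then $\Theta_{\sigma_-}=\Theta$, so $r(\sigma_-)=n$, and $\sigma_-$ is not full by (i). Every full state has $r\ge g\ge n$, and every other state has $r\ge n$ by Lemma \ref{lem:rank}. Corollary \ref{cor:w} gives $s(K_n)=-2n$.

Let $\sigma_+$ be the state with one block in each handle. Its graph has one edge over each petal of $\Omega$, so $H_1(\Theta_{\sigma_+})\to H_1(\Omega)$ is injective. By Lemma \ref{lem:rank}, $\sigma_+$ must be full. Hence $r(\sigma_+)=g$.

Write $w_\pm=w_{\sigma_\pm}$. Since $w_-$ is non-torsion and $H^0_{Lee}(K_n)$ has rank one, there is a $\lambda\in\Q$ for which
\[ w=w_+-\lambda X^{g-n}w_- \]
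is torsion. It has degree $1-2g$. We claim that $X^{n-1}w\ne0$.

By Proposition \ref{prop:HH}, $H^0_{Lee}(K_n)$ is the quotient of $\bigoplus_\sigma M_{\sigma,\sigma}$ by the span of the elements $hx-xh$. Here $h\in\iota_\tau\Lambda\iota_\sigma$ is a dot or a saddle, and $x\in M_{\sigma,\tau}$ is homogeneous. Let $\pi$ be the projection of $\bigoplus_\sigma M_{\sigma,\sigma}$ onto the summands of the full states.

The map $\pi$ either fixes or kills $hx-xh$, unless $h$ is a saddle between a full state and a state that is not full. In that case $hx-xh$ has degree at most $1-2(g+n)$, by Lemma \ref{lem:barrier}. So $\pi$ descends to $H^0_{Lee}(K_n)$ in all degrees greater than $1-2(g+n)$.

The class $X^{n-1}w$ has degree $3-2(g+n)$, and
\[ \pi(X^{n-1}w)=X^{n-1}w_+\neq0 \]
by Corollary \ref{cor:w}. This proves the claim, so $\uX(K_n)\ge n$. By \eqref{eq:AD} and Lemma \ref{lem:u}, we also have $\uX(K_n)\le u(K_n)\le n$.
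\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
If $\uX(K)=0$, then the reduced Khovanov homology of $K$ has rank one, so $K$ is the unknot \cite{KM}. Together with \eqref{eq:AD}, this shows that no other pairs occur. The unknot realizes $(0,0)$.

For $1\le a\le b$, let $K$ be the connected sum of $K_a$ and $b-a$ left-handed trefoils. Then $u(K)\le b$ and $s(K)=-2b$. Since $s$ is additive and $|s|\le2u$ \cite{Ras}, we get $u(K)=b$.

Up to a shift, the Lee complex of a connected sum is the tensor product over $\Q[X]$ of the complexes of its summands. By the K\"unneth formula, $\uX$ of a sum is the maximum of its values on the summands. The trefoil has $\uX\le1$, so $\uX(K)=a$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:A}]
The module $H_{Lee}(K_{2n-1})$ has a summand $\Q[X]/(X^{2n-1})$. As a $\Q[t]$-module, this has a summand $\Q[t]/(t^n)$.
\end{proof}

\section{Long Knight Moves}

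In this section $t=0$, so $\cA=\Q[X]/(X^2)$. We will isolate a class in $H^0_{Kh}$ by showing that $H^{-1}_{Kh}$ vanishes wherever a short knight move could reach. The surface is built from an expander, obtained by Pinsker's standard argument \cite{Pin}.

Fix $\ell\ge1$, and put $k=9\ell$ and $\kappa=100k$.

\begin{lem}\label{lem:exp}
There is a $20$-regular bipartite multigraph with $\kappa$ vertices on each side and the following property. Every nonempty set $U$ of vertices on one side has more than $\frac32|U|$ neighbors if $|U|\le\kappa/2$, and more than $10|U|$ neighbors if $|U|\le k$.
\end{lem}

\begin{proof}
Take the union of $20$ independent random perfect matchings. Suppose $\beta\ge1$ and $\beta i\le\kappa$. The probability that some set of size $i$ on a given side has at most $\beta i$ neighbors is at most
\[ \binom{\kappa}{i}\binom{\kappa}{\lfloor\beta i\rfloor}\Big(\frac{\beta i}{\kappa}\Big)^{20i}\le\Big[\beta\exp(1+\beta)\Big(\frac{\beta i}{\kappa}\Big)^{19-\beta}\Big]^i. \]
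The bracket is less than $1/8$ when $\beta=3/2$ and $i\le\kappa/2$, and also when $\beta=10$ and $i\le\kappa/100$. The total probability of failure is less than $4/7$.
\end{proof}

Let $\cE$ be the edge set of this multigraph. Call the vertices on its two sides \emph{rows} and \emph{columns}, and identify each vertex with the set of its $20$ edges.

On the boundary of a ball, draw the following disjoint plane graphs: a $20$-cycle for each row, and two vertices joined by $20$ parallel edges for each column. Label their edges by the elements of that row or column, and thicken their vertices to disks.

For each $j\in\cE$, attach a handle with its bottom foot on the row edge labeled $j$ and its top foot on the column edge labeled $j$. Each foot touches the two disks at the ends of its edge. Run two strips along the handle, joining the two disks at one foot to the two disks at the other. Finally, join different components by handles that carry one strip each, until the surface is connected.

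Embed the handlebody in $S^3$. We obtain a band surface $R$ with $n\le2|\cE|=36000\,\ell$. Put $K=K(R,N)$ for large $N$.

A state is now a subset $S\subset\cE$, namely the set of handles whose two strips form one block. The link $L_{S,S'}$ is the boundary of a neighborhood of the plane graph that consists of all vertices, the row edges in $S$, and the column edges in $S'$. So its components are counted as follows:
\begin{equation}\label{eq:count}
\begin{aligned}
&\text{a row with $i$ edges gives $20-i$ if $i<20$, and $2$ if $i=20$;}\\
&\text{a column with $i$ edges gives $i$ if $i>0$, and $2$ if $i=0$.}
\end{aligned}
\end{equation}
Suppose that $S$ meets $x(S)$ columns and contains $y(S)$ rows. Regularity gives $y(S)\le x(S)$. By \eqref{eq:count}, the generator of $M_{S,S}$ has degree
\[ j_0-2\big(x(S)-y(S)\big),\qquad\text{where } j_0=22\kappa-e-n. \]
This equals $j_0$ both for $S=\emptyset$ and for $S=\cE$.

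Define
\[ \cS_-=\{S:x(S)\le k\},\qquad \cS_+=\{S:\kappa-y(S)\le k\}. \]
These families are disjoint. Passing to complements and exchanging rows with columns exchanges the two families and preserves \eqref{eq:count}. For a family $\cS$ of states, put $\iota_{\cS}=\sum_{S\in\cS}\iota_S$ and
\[ \HH_*[\cS]=\HH_*(\iota_{\cS}\Lambda\iota_{\cS},\,\iota_{\cS}M\iota_{\cS}). \]

\begin{lem}\label{lem:split}
In degrees greater than $j_0-6\ell$, we have $\HH_*(\Lambda,M)\cong\HH_*[\cS_-]\oplus\HH_*[\cS_+]$.
\end{lem}

\begin{proof}
Call a state $Z$ \emph{intermediate} if $x=x(Z)\ge k$ and $\kappa-y=\kappa-y(Z)\ge k$. We first show that such a state has $x-y\ge k/3=3\ell$.

If $y\le\kappa/2$, then $x\ge\frac32y$, so $x-y\ge x/3$. If $y>\kappa/2$, then $Z$ misses $\kappa-x<\kappa/2$ columns, and their neighbors are among the $\kappa-y$ rows not contained in $Z$. So $\kappa-y\ge\frac32(\kappa-x)$, which gives $x-y\ge(\kappa-y)/3$.

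Now use the Hochschild complex relative to the idempotents. It is spanned by homogeneous tensors in
\[ M_{S_p,S_0}\otimes\iota_{S_0}\Lambda\iota_{S_1}\otimes\dots\otimes\iota_{S_{p-1}}\Lambda\iota_{S_p}. \]
The space $\iota_S\Lambda\iota_{S'}$ lies in degrees at most $-|S\triangle S'|$. Join $S_0,\dots,S_p$ in order by shortest paths in the cube of states, and let $\Xi$ be the total length. Then the tensor has degree at most $c(S_p,S_0)-e-n-\Xi$.

Each saddle changes $c$ by one, so $c(S_p,S_0)\le c(Z,Z)+\Xi$ for every state $Z$ on the path. The tensor therefore has degree at most $j_0-2(x(Z)-y(Z))$ for every such $Z$.

Suppose that the $S_i$ lie neither all in $\cS_-$ nor all in $\cS_+$. Then the path contains either a state outside both families, or a state of $\cS_-$ adjacent to a state outside $\cS_-$. In the second case that state has $y\le x=k$. In both cases it is intermediate, so the tensor has degree at most $j_0-6\ell$.
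\end{proof}

\begin{lem}\label{lem:reduce}
There are graded isomorphisms $\HH_*[\cS_-]\cong\HH_*[\{\emptyset\}]$ and $\HH_*[\cS_+]\cong\HH_*[\{\cE\}]$.
\end{lem}

\begin{proof}
The two matchings of four points play symmetric roles in $\Lambda_2$, so it is enough to treat $\cS_-$. Let $\cS\subset\cS_-$ be closed under taking subsets, and let $S\neq\emptyset$ be a maximal member. We show that removing $S$ does not change $\HH_*[\cS]$. The lemma then follows by induction.

Suppose first that some $j\in S$ lies in a row that is not contained in $S$. By \eqref{eq:count}, the saddle $L_{S',Z}\to L_{S'\cup\{j\},Z}$ is a merge for every $S'\subset S\setminus\{j\}$ and every $Z$.

Otherwise $S$ is a union of at most $k$ rows. It has $20y(S)$ elements and meets more than $10y(S)$ columns, so some $j\in S$ is the only element of $S$ in its column. Then $L_{Z,S'}\to L_{Z,S'\cup\{j\}}$ is a merge for all such $S'$ and $Z$. We treat the first case; the second follows by exchanging left and right.

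Put $\Lambda'=\iota_{\cS}\Lambda\iota_{\cS}$, $M'=\iota_{\cS}M\iota_{\cS}$ and $\varepsilon=\iota_{\cS}-\iota_S$. We will prove that
\begin{equation}\label{eq:ind}
\Lambda'\varepsilon\otimes^{\mathbf L}_{\varepsilon\Lambda'\varepsilon}\varepsilon M'\longrightarrow M'
\end{equation}
is a quasi-isomorphism. This suffices, because the trace property of Hochschild homology then gives $\HH_*(\Lambda',M')\cong\HH_*(\varepsilon\Lambda'\varepsilon,\varepsilon M'\varepsilon)$. The map is clearly a quasi-isomorphism after multiplying on the left by $\varepsilon$, so only the summand $\iota_S$ needs checking.

Let $0$ and $1$ be the matchings of four points with two blocks and one block, respectively. Let $X,X'$ be the dots on the two arcs of $0$, and let $h$ be the saddle from $0$ to $1$. Consider the complex of right $\Lambda_2$-modules
\[ W=\big(\cdots\xrightarrow{X-X'}\iota_0\Lambda_2\xrightarrow{X+X'}\iota_0\Lambda_2\xrightarrow{X-X'}\iota_0\Lambda_2\xrightarrow{\ h\ }\iota_1\Lambda_2\big). \]
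For a left module $B$, the complex $W\otimes_{\Lambda_2}B$ is acyclic if $\iota_0B$ is free over $\cA\otimes\cA$ and $h$ induces an isomorphism $\iota_0B/(X-X')\to\iota_1B$. By Lemma \ref{lem:saddle}, this holds whenever $h$ acts as a merge of unlinks. In particular, $W\iota_0$ is acyclic.

Let $W_S$ be the tensor product of $W$ for each handle in $S$, of $\iota_0\Lambda_2$ for each handle in $\cE\setminus S$, and of $\Lambda_1$ for each remaining box. Its last term is $\iota_S\Lambda$. Its other terms are sums of shifts of modules $\iota_{S'}\Lambda$ with $S'\subsetneq S$.

Since $S$ is maximal, every other $Z\in\cS$ misses an element of $S$, and so $W_S\iota_Z$ is acyclic. Deleting the last term of $W_S\varepsilon$ therefore leaves a projective resolution of $\iota_S\Lambda'\varepsilon$ over $\varepsilon\Lambda'\varepsilon$. It follows that the cone of the $\iota_S$ summand of \eqref{eq:ind} is $W_S\otimes_\Lambda M\iota_{\cS}$.

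This is the total complex of a multicomplex that is bounded above in every direction. It is acyclic in the direction of $j$, because all the saddles in that direction are merges. So the cone is acyclic.
\end{proof}

\begin{lem}\label{lem:single}
For $S=\emptyset$ or $S=\cE$, the space $\HH_0[\{S\}]$ is one-dimensional in degree $j_0$, and $\HH_1[\{S\}]$ lies in degree $j_0-2$.
\end{lem}

\begin{proof}
The algebra $\iota_S\Lambda\iota_S$ has one tensor factor $\cA$ for each arc of the matchings of $S$. Such an arc appears in $L_{S,S}$ at the bottom of its box and at the top, say on components $C_1$ and $C_2$. Its dot acts on the left as $\epsilon Y_{C_1}$ and on the right as $\epsilon Y_{C_2}$, with the same sign $\epsilon$. After an automorphism of that factor, we may take $\epsilon=1$.

Form a graph whose vertices are the components of $L_{S,S}$, with an edge from $C_1$ to $C_2$ for each arc. It is connected, because $K$ is a knot and the boxes of $K$ contain pure braids.

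If $C_1\neq C_2$, then $M_{S,S}$ is free as a bimodule over the corresponding factor. Taking Hochschild homology for that factor just sets $Y_{C_1}=Y_{C_2}$. After contracting a spanning tree in this way, we are left with $\HH_*(\cA^{\otimes b},\cA)$ for some $b$. Here the generator of the module $\cA$ has degree $j_0$, and each factor acts on both sides by multiplication.

Use the periodic bimodule resolution of each factor, whose maps are $X\otimes1\mp1\otimes X$. In the resulting complex the first differential is zero, and the image of the second is $2X\cdot q^{-2}\cA^{\oplus b}$. Thus $\HH_0=\cA$ and $\HH_1=q^{-2}(\cA/X)^{\oplus b}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Lemma \ref{lem:u}, $u(K)\le36000\,\ell$. Proposition \ref{prop:HH} and Lemmas \ref{lem:split}, \ref{lem:reduce} and \ref{lem:single} give
\[ \dim H^{0,j_0}_{Kh}(K)=2,\qquad H^{1}_{Kh}(K)=0,\qquad H^{-1,\,j_0-4l}_{Kh}(K)=0\quad\text{for }1\le l\le\ell. \]
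A pawn move accounts for at most one of the two dimensions in bigrading $(0,j_0)$. The other cannot belong to a knight move of length at most $\ell$.
\end{proof}

\end{document}
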